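\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\wcal}{\mathcal{W}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\CO}{\mathcal{CO}}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\lead}{lt}

\newtheorem{mmt}{Theorem}
\newtheorem*{theou}{Theorem}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[A Torelli theorem for very affine varieties]{A Torelli Theorem for Fukaya Categories of Very Affine Varieties}
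\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth closed subvariety of an algebraic torus, with $c_1(U)=0$. We show that the integral wrapped Fukaya category of $U$, as an abstract $\Z/2$-graded category, determines the intrinsic tropical variety of $U$ with its multiplicities. For nondegenerate hypersurfaces in $(\C^*)^n$, $n\ge 3$, the category is therefore a complete invariant: it determines the Newton polytope, the symplectic manifold and the deformation type.
\end{abstract}

\maketitle

A smooth affine variety $U$ is a Weinstein manifold in an essentially unique way, so it has a wrapped Fukaya category $\wcal(U)$. For a nondegenerate hypersurface $\hcal\subset(\C^*)^n$ this category is known. Ruddat--Sibilla--Treumann--Zaslow \cite{RSTZ} built a skeleton of $\hcal$ from a triangulation of the Newton polytope $Q$. Gammage--Shende \cite{GS}, under a hypothesis later removed by Zhou \cite{Zh}, proved that it is a Lagrangian skeleton. This identifies $\wcal(\hcal)$ with coherent sheaves on the boundary of a toric stack \cite{GS, GPS2}.

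These results lead from the polytope to the skeleton, then to the symplectic manifold, then to the category. We prove that the polytope can be recovered from the category. This is a case of a reconstruction theorem for subvarieties of tori of any codimension, with no genericity assumption. The mechanism can be seen in dimension one.

\subsection{Example: the pair-of-pants.}
Let $\hcal=\{x+y=1\}\subset(\C^*)^2$. The Hochschild cohomology of $\wcal(\hcal)$ is the symplectic cohomology $SH^*(\hcal)$. Modulo nilpotents, it is the ring
\[ \C[x_1,x_2,x_3]/(x_1x_2,\;x_2x_3,\;x_3x_1), \]
where $x_i$ comes from the loop $\gamma_i$ around the $i$-th puncture. Its spectrum is a union of three axes. The ring thus knows that the tropical line has three rays, but it does not know how they sit in a plane.

The odd classes supply this information. They act through the bracket as the vector fields
\[ \sum_i f_i(x_i)\,x_i\partial_{x_i},\qquad f_1(0)+f_2(0)+f_3(0)=0. \]
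The constraint appears because the constant terms come from $H^1(\hcal)$. Such a vector field is locally finite only if every $f_i$ is constant. So the category singles out a two-dimensional torus. The weights of $x_1,x_2,x_3$ under this torus add up to zero, and we have found the tropical line.

\subsection{Set-up and Summary of results}
A variety is {\em very affine} if it has a closed embedding in an algebraic torus. Our varieties are complex, smooth, connected and of positive dimension. Two affine varieties are {\em symplectomorphic} if their Liouville completions are. They are {\em deformation equivalent} if they are joined by a chain of families with connected bases, each the complement in a smooth projective family of a relative simple normal crossing divisor that supports a relatively ample divisor.

For $k=\Z$ or $\C$, we say that $\wcal(U)$ and $\wcal(U')$ are {\em equivalent over $k$} if they are Morita equivalent as $\Z/2$-graded $A_\infty$-categories with coefficients in $k$. A $\Z$-graded derived equivalence, for any choice of gradings, gives such an equivalence. We never assume that it is induced by a map between $U$ and $U'$.

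Let $M,N$ be dual lattices of rank $n$, and let $f$ be a Laurent polynomial on $M_{\C^*}=M\otimes\C^*$ with Newton polytope $Q\subset N_\R$. The hypersurface $\hcal=\{f=0\}$ is {\em nondegenerate} if $0$ is a regular value of the truncation of $f$ to each face of $Q$, including $Q$ itself.

\begin{maintheo}
Let $\hcal,\hcal'$ be nondegenerate hypersurfaces in tori of dimension at least $3$, with full-dimensional Newton polytopes $Q,Q'$. The following are equivalent.
\begin{enumerate}
\item $\wcal(\hcal)$ and $\wcal(\hcal')$ are equivalent over $\Z$.
\item $\hcal$ and $\hcal'$ are symplectomorphic.
\item $\hcal$ and $\hcal'$ are deformation equivalent.
\item An affine isomorphism of lattices takes $Q$ to $Q'$.
\end{enumerate}
One may replace $\Z$ by $\C$ in (1), unless the primitive edge vectors of $Q$ are all parallel modulo some prime.
\end{maintheo}

The substance is the implication (1) $\Rightarrow$ (4). It follows from a general result, Theorem \ref{reconstruct}: {\em for every very affine $U$ with $c_1(U)=0$, the category $\wcal(U)$ determines the tropical variety of $U$ with its lattice and multiplicities.} For the complement of an essential complex hyperplane arrangement, this recovers the Bergman fan of the matroid. We also prove that the only very affine varieties with the same $\Z$-graded integral category as $\hcal$ are the nondegenerate hypersurfaces with polytope $Q$ (Theorem \ref{unique}).

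\begin{remark}
One hypersurface has many skeleta and many mirrors, since one may change the triangulation and the origin. By \cite{GS, Zh}, the Main Theorem says that these choices account for all cases in which the skeleta thicken to symplectomorphic manifolds. Under the condition on edges, they also account for all cases in which the complex toric boundaries have equivalent $\Z/2$-graded derived categories.
\end{remark}

\begin{remark}
The bound $n\ge3$ is needed, because a curve is determined symplectically by its genus and number of punctures. We do not know whether the condition on edges is needed over $\C$. It holds whenever $Q$ has a smooth vertex. We make no claim about affine varieties that are not very affine.
\end{remark}

\subsection{Sketch of Proof}
The ring $SH^*(U)$ is graded by $H_1(U)$. We first show that this graded ring determines the tropical variety, and then that enough of the grading is intrinsic to the category.
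\begin{enumerate}
\item A spectral sequence computes $SH^*(U)$ from the boundary strata of a compactification. In a generic homology class $\nu$, only corners contribute. Their action levels in class $k\nu$ separate linearly in $k$, and with the Leibniz rule this kills every differential. It follows that the top cones of the tropical variety give toric irreducible components of the spectrum of $SH^*(U)$.
\item Odd classes act on these components as vector fields, and the BV operator computes their divergence with respect to the invariant volume form. The divergence is therefore a regular function. This excludes locally nilpotent vector fields of nonzero weight, and forces every locally finite one to come from $H^1(U)$.
\item An equivalence puts two gradings on one ring. Step (2) shows that they have the same toric components and agree on each of them.
\end{enumerate}

\subsection{Related works}
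The model for results of this kind is the theorem of Bondal and Orlov \cite{BO}, which recovers a variety with ample or anti-ample canonical class from its derived category. It does not apply to the mirrors above, which are singular and have trivial dualizing sheaf. On the symplectic side, graded marked surfaces are classified by their partially wrapped Fukaya categories \cite{LP, APS}. Hu and Shende \cite{HS} proved that any symplectomorphism of Weinstein manifolds gives an equivalence of wrapped Fukaya categories. The Main Theorem is a converse for hypersurfaces. There is no converse in general, since every flexible Weinstein manifold has zero category.

The closest earlier work is that of Ganatra and Pomerleano \cite{GP}. They constructed the spectral sequence that we use, and proved degeneration in many cases, some by an argument with homology classes of orbits. They also related $SH^0$ of log Calabi--Yau varieties to the dual complex, as Pascaleff \cite{Pa} had done for surfaces. These papers compute $SH^*$ from a compactification, whereas we recover data of the compactification from the category. The recent preprint \cite{SYZ} uses the BV structure to reconstruct mirrors from a given SYZ fibration.

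The passage from $\wcal(U)$ to $SH^*(U)$ is due to Ganatra \cite{G1, G2}. Our treatment of derivations borrows from affine geometry. The homogeneous locally nilpotent derivations of toric varieties go back to Demazure \cite{De}, and the reduction to them by taking an extreme term is used by Flenner and Zaidenberg \cite{FZ}.

\subsection{Outline}
Sections \ref{s:trop} and \ref{s:sh} collect what we need from tropical geometry and Floer theory. Section \ref{s:main} states the general theorems. Sections \ref{s:comp} and \ref{s:vect} prove them and deduce the Main Theorem.

\section{Tropical Geometry}\label{s:trop}

\subsection{Boundary divisors and meridians}
Let $U$ be very affine of dimension $d$, and put
\[ M_U=H_1(U;\Z)/\text{torsion}. \]
Choose a smooth projective compactification $X$ with simple normal crossing boundary $D=\bigcup D_i$, and integers $\kappa_i>0$ such that $\sum\kappa_iD_i$ is ample. After blowing up strata, we may assume that every nonempty $D_I=\bigcap_{i\in I}D_i$ is connected. Let $\gamma_i\in M_U$ be the class of a small loop around $D_i$.

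A {\em multiplicity vector} is a tuple $v=(v_i)$ of nonnegative integers whose support $I(v)$ satisfies $D_{I(v)}\neq\emptyset$. We set
\[ \gamma(v)=\sum v_i\gamma_i,\qquad w(v)=\sum\kappa_iv_i. \]

\begin{lemma}\label{l:nonzero}
If $v\ne0$, then $\gamma(v)\neq0$.
\end{lemma}
\begin{proof}
Take a small holomorphic disk in $X$ that meets $D$ only at its center, with contact order $v_i$ along $D_i$. Its boundary has class $\gamma(v)$. Suppose this class vanishes. Then every coordinate of a closed embedding $U\subset(\C^*)^n$ has winding number zero, so it has no zero or pole at the center. The punctured disk thus has a limit in the torus. The limit lies in $U$ because $U$ is closed, a contradiction.
\end{proof}

\subsection{Sheets and the tropical variety}
\begin{definition}
A {\em sheet} is a set $I$ of $d$ indices such that $D_I\ne\emptyset$ and the $\gamma_i$, $i\in I$, are linearly independent. Let $\sigma_I$, $L_I$ and $V_I$ be the closed cone, the lattice and the real vector space that these $\gamma_i$ generate.

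A vector $\nu\in M_U$ is {\em generic} if it lies in none of the following subspaces:
\begin{itemize}
\item the spans of $\{\gamma_i\}_{i\in J}$, for $D_J\neq\emptyset$, that have dimension less than $d$;
\item the intersections $V_I\cap V_J$, for sheets with $V_I\ne V_J$.
\end{itemize}
A sheet {\em passes through} $\nu$ if $\nu\in\sigma_I$.
\end{definition}

If $\gamma(v)$ is generic, then $I(v)$ is a sheet. The sheets through a generic vector all have the same span, and their cones contain the vector in their relative interiors.

\begin{definition}
The {\em tropical variety} $\Trop(U)\subset M_U\otimes\R$ is the union of the cones $\sigma_I$ of the sheets, with multiplicity at a generic $\nu$ given by
\begin{equation}\label{e:mult}
\sum_{I \text{ through } \nu}[\,M_U\cap V_I:L_I\,].
\end{equation}
Let $M_U^0\subset M_U$ be the sum of the lattices $L_I$, and let $M_U^{\rm sat}$ be its saturation.
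\end{definition}

This agrees with the usual notion in the following sense.

\begin{theou}[\cite{HKT}, {\cite[Theorem 2.5]{Cu}}]
For a closed embedding of $U$ in a torus $T$, the push-forward of $\Trop(U)$ under $M_U\to H_1(T;\Z)$ is the tropicalization of $U\subset T$, with its multiplicities. Its support contains the image of every $\gamma(v)$.
\end{theou}

A tropicalization has pure dimension $d$, so sheets exist. Put $q(U)=\frac12b_1(X)$. If $q(U)=0$, then $H^1(U;\Z)=\mathcal O(U)^*/\C^*$. In that case $M_U\otimes\C^*$ is the intrinsic torus of $U$, the variety $U$ is closed in it, and $\Trop(U)$ is the usual tropicalization there. Moreover $M_U^{\rm sat}=M_U$, since a unit with no zero or pole along $D$ is constant.

\subsection{Hypersurfaces}
Let $f$ be any reduced Laurent polynomial. The tropicalization of $\{f=0\}$ consists of the inner normal cones of the edges of $Q$, with the lattice lengths of the edges as multiplicities. It determines $Q$ up to translation \cite[Chapter 3]{MS}. We write $\Vol$ for the normalized volume.

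\begin{proposition}\label{p:hyp}
Let $\hcal\subset M_{\C^*}$ be nondegenerate, with $\dim Q=n\ge3$.
\begin{enumerate}
\item $M_\hcal=M$, $q(\hcal)=0$, $c_1(\hcal)=0$ and $|\chi(\hcal)|=\Vol(Q)$.
\item For a suitable $X$ the following holds. If an edge has primitive vector $e$ and length $\ell$, then exactly $\ell$ sheets pass through a generic point of its normal cone, and each has $L_I=M\cap e^\perp$.
\item All nondegenerate hypersurfaces with polytope $Q$ are deformation equivalent.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \cite{DK}, the map $H^i(M_{\C^*};\Q)\to H^i(\hcal;\Q)$ is an isomorphism for $i<n-1$. So $H^1(\hcal;\Q)$ is spanned by units, which gives $q=0$, and $M_\hcal$ has finite index in $M$. If the index were larger than one, the preimage of $\hcal$ in the corresponding covering torus would be disconnected. That preimage is again nondegenerate, so this contradicts the case $i=0$. The Poincar\'e residue trivializes the canonical bundle. The formula for $\chi$ is Kouchnirenko's \cite{Ko}.

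(2), (3) Take a smooth projective toric variety whose fan refines the normal fan of $Q$. The closure of $\hcal$ is transverse to every orbit, and it meets each one-dimensional orbit belonging to the given edge in $\ell$ points. Blowing up strata only subdivides the cones unimodularly. This gives (2). The same toric variety serves for the connected family of all nondegenerate $f$ with polytope $Q$, which gives (3).
\end{proof}

\section{Symplectic Cohomology and the Wrapped Fukaya Category}\label{s:sh}

\subsection{Weights and the BV operator}
Symplectic cohomology $SH^*(U;\Z)$ is a $\Z/2$-graded BV algebra, with BV operator $\Delta$; see \cite{Se}. If $c_1(U)=0$, a trivialization of the canonical bundle lifts the grading to $\Z$, and $\Delta$ has degree $-1$. There is a ring map $H^*(U)\to SH^*(U)$, and $\Delta$ vanishes on its image.

The homology classes of orbits give a second grading, which we call {\em weight}:
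\[ A:=SH^*(U;\C)=\bigoplus_{\nu\in M_U}A_\nu. \]
We choose the sign so that a simple orbit around $D_i$ has weight $\gamma_i$. Products add weights and $\Delta$ preserves them. For odd $\eta\in A$ put
\begin{equation}\label{e:delta}
\delta_\eta(a)=\Delta(\eta a)-\Delta(\eta)\,a+\eta\,\Delta(a).
\end{equation}
Up to sign this is the bracket with $\eta$. It is a derivation by the BV identity. The next lemma is standard, and we recall the argument.

\begin{lemma}\label{l:euler}
With a suitable choice of the sign of $\Delta$, for $\xi\in H^1(U;\C)$ and $a\in A_\nu$ we have
\[ \delta_\xi(a)=\Delta(\xi a)+\xi\Delta(a)=\la\xi,\nu\ra\,a. \]
\end{lemma}
\begin{proof}
We may take $\xi$ dual to a cooriented real hypersurface $Y$. Consider continuation cylinders $u(s,t)$ whose output marker is rotated by $\theta$ from the input marker, subject to $u(0,t_0)\in Y$. A $1$-cycle in the torus of parameters $(\theta,t_0)$ defines an endomorphism of $A$ that depends additively on its homology class. The incidence condition alone gives multiplication by $\xi$. By gluing, the cycle $\{t_0=0\}$ gives $\Delta(\xi a)$, and the cycle $\{t_0=\theta\}$ gives $-\xi\Delta(a)$, with the Koszul sign of two odd operations. The difference of these cycles is, up to orientation, $\{\theta=0\}$. This last cycle counts ordinary continuation cylinders, each weighted by the intersection number of $u(0,\cdot)$ with $Y$. That number is $\la\xi,\nu\ra$ up to a universal sign.
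\end{proof}

\subsection{The logarithmic spectral sequence}
Let $S_I$ be the normal torus bundle of the open stratum of $D_I$, with $S_\emptyset=U$.

\begin{theou}[{\cite[Theorem 1.1]{GP}}]
Over any coefficient ring, there is a multiplicative spectral sequence converging to $SH^*(U)$, compatible with the $H_1(U)$-grading, whose first page is the ring
\[ E_1=\bigoplus_v H^*(S_{I(v)})\,t^v. \]
The sum is over multiplicity vectors. The product adds multiplicity vectors, and multiplies cohomology classes after restriction to the common stratum. It is zero if that stratum is empty.
\end{theou}

Here $t^v$ is even, of weight $\gamma(v)$ and of {\em level} $w(v)$. The differential $d_r$ lowers the level by $r$. The page $E_\infty$ is the associated graded ring of an increasing, exhaustive filtration $F_w$, $w\ge0$. By Lemma \ref{l:nonzero}, only $v=0$ contributes in weight zero. Hence
\begin{equation}\label{e:wt0}
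SH^*(U;\Z)_0=H^*(U;\Z),\qquad A_0=H^*(U;\C).
\end{equation}

\subsection{What an equivalence preserves}
The cocores generate $\wcal(U)$, and $U$ is non-degenerate in Ganatra's sense \cite{CDGG, GPS1}. We therefore have the following.

\begin{theou}[{\cite[Theorem 1.1]{G1}, \cite[Theorem 1]{G2}}]
Over any field, the maps
\[ \OC:HH_*(\wcal(U))\to SH^{*+d}(U),\qquad \CO:SH^*(U)\to HH^*(\wcal(U)) \]
are isomorphisms. The map $\CO$ is a ring map, $\OC$ is a module map over it, and $\OC$ takes the Connes operator $B$ to $\Delta$, up to the choice of signs.
\end{theou}

\begin{proposition}\label{p:morita}
Suppose $\wcal(U)$ and $\wcal(U')$ are equivalent over $k$.
\begin{enumerate}
\item There are an isomorphism of $\Z/2$-graded rings $\phi:A\to A'$ and a sign $\epsilon$ with $\phi(\delta_\eta a)=\epsilon\,\delta_{\phi\eta}(\phi a)$ for all odd $\eta$ and even $a$.
\item If $k=\Z$, then $\phi$ identifies the images of $SH^*(U;\Z)$ and $SH^*(U';\Z)$.
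\item $|\chi(U)|=|\chi(U')|$. If the equivalence is $\Z$-graded and $\dim U=\dim U'$, then $U$ and $U'$ have the same Betti numbers.
\end{enumerate}
\end{proposition}
\begin{proof}
A Morita equivalence preserves $HH^*$ and $HH_*$ with the cup product, the bracket, the cap product $\iota$ and $B$. Let $\phi$ be the induced map on $HH^*$, transported by $\CO$.

(1) On Hochschild homology we have $\iota_{[\alpha,\beta]}=\pm[[B,\iota_\alpha],\iota_\beta]$; see \cite{TT}. Transport this by $\OC$ and evaluate on $1\in A$. The result is $[\CO\eta,\CO a]=\pm\CO(\delta_\eta a)$, with a sign independent of the odd class $\eta$ and the even class $a$.

(2) The maps $\OC$ and $\CO$ are defined over $\Z$. Hochschild chains and Floer cochains commute with change of coefficients. Since $\OC$ is an isomorphism over $\Q$ and over every $\mathbb F_p$, it is one over $\Z$. So $\Omega'=\OC^{-1}(1)$ is an integral class for $U'$. For integral $a$, let $\alpha'$ be the integral Hochschild class of $\wcal(U')$ that corresponds to $\CO(a)$. Then $\phi(a)=\pm\OC(\iota_{\alpha'}\Omega')$ is integral. The same applies to $\phi^{-1}$.

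(3) The operator $\Delta$ vanishes on $A_0$. For $\nu\ne0$, Lemma \ref{l:euler} gives a contracting homotopy of $(A_\nu,\Delta)$. So the homology of $(HH_*,B)$ is $H^{*+d}(U;\C)$.
\end{proof}

\section{Main Results}\label{s:main}
Let $\nil\subset A$ be the ideal of nilpotent elements. It contains all odd elements, so $R=A/\nil$ is a reduced commutative ring. Minimal primes are homogeneous for every grading by a torsion-free abelian group. In particular $R$ is graded by weight, and each minimal prime $\p\subset R$ has a monoid of weights
\[ S_\p=\{\nu\in M_U:(R/\p)_\nu\ne0\}. \]
Let $L_\p$ be the lattice generated by $S_\p$. We call $\p$ a {\em toric component} if $L_\p$ has rank at least $d$.

\begin{mmt}\label{components}
Let $U$ be any very affine variety of dimension $d$.
\begin{enumerate}
\item If $\p$ is a toric component, then $L_\p$ has rank $d$, and $R/\p\cong\C[S_\p]$ as a graded ring.
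\item For generic $\nu$, the sheets $I$ through $\nu$ correspond bijectively to the toric components $\p$ with $\nu\in\Q_{>0}\,S_\p$. Under this bijection $L_I=L_\p$.
\item For any symplectomorphism from $U$ to a very affine $U'$, the induced map $M_U\to M_{U'}$ takes $\Trop(U)$ to $\Trop(U')$, with multiplicities.
\end{enumerate}
\end{mmt}

The definition of a toric component uses the weights, which an abstract category does not come with. The next theorem removes this dependence.

\begin{mmt}\label{reconstruct}
Let $U,U'$ be very affine with $c_1=0$, and suppose $\wcal(U)$ and $\wcal(U')$ are equivalent over $k$. Then $\dim U=\dim U'$, and $\phi$ induces a bijection of toric components. There is an isomorphism $g:M_U^0\to M_{U'}^0$ such that $g(S_\p)=S_{\phi(\p)}$ for every toric component $\p$.

If $k=\Z$, then $g$ extends to an isomorphism $M_U^{\rm sat}\to M_{U'}^{\rm sat}$ that takes $\Trop(U)$ to $\Trop(U')$, with multiplicities.
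\end{mmt}

\begin{mmt}\label{unique}
Let $U$ be very affine with $c_1(U)=0$ and $q(U)=0$. Consider the very affine $U'$ with $c_1(U')=0$ such that, for some choice of gradings, there is a $\Z$-graded equivalence $\wcal(U')\simeq\wcal(U)$ over $\Z$.
\begin{enumerate}
\item They fall into finitely many deformation classes.
\item If $U$ is a nondegenerate hypersurface in $(\C^*)^n$, $n\ge3$, with full-dimensional polytope $Q$, then each $U'$ is isomorphic to a nondegenerate hypersurface with polytope $Q$.
\end{enumerate}
\end{mmt}

\section{Toric Components: Proof of Theorem \ref{components}}\label{s:comp}

\subsection{Degeneration in generic weights}
We use complex coefficients. For a sheet $I$, the space $S_I$ is a $d$-torus whose coordinate circles have classes $\gamma_i$. These are independent, so the restriction $H^1(U)\to H^1(S_I)$ is onto.

For generic $\nu\in\sigma_I\cap L_I$, let $t_I^\nu$ denote the monomial $t^v$ with $I(v)=I$ and $\gamma(v)=\nu$. Its level is $w_I(\nu)$, where $w_I$ is the linear function on $V_I$ with $w_I(\gamma_i)=\kappa_i$. In a generic weight,
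\[ (E_1)_\nu=\bigoplus_{I:\ \nu\in\sigma_I\cap L_I}H^*(S_I)\,t_I^\nu. \]
Monomials on the same sheet multiply by adding exponents. Monomials on different sheets have product zero.

\begin{proposition}\label{p:degen}
All differentials vanish in every generic weight.
\end{proposition}
\begin{proof}
Let $\nu$ be generic. Choose $c>0$ smaller than every nonzero difference $|w_I(\nu)-w_J(\nu)|$, for sheets $I,J$ through $\nu$. For $j\ge1$, the levels in weight $j\nu$ are among the numbers $j\,w_I(\nu)$. Hence $d_s=0$ in weight $j\nu$ for all $s\le jc$.

Suppose $r$ is the least integer with $d_r\ne0$ in weight $\nu$. Take $a$ with $b=d_ra\ne0$, and a sheet $J$ on which $b$ has a nonzero component. Choose $j>r/c$. Then $E_r=E_1$ in the weights $\nu$, $j\nu$ and $(j+1)\nu$, and $d_r=0$ in the last two. By the Leibniz rule,
\[ 0=d_r(t_J^{j\nu}\,a)=t_J^{j\nu}\,b. \]
The right side is nonzero in $E_1$, a contradiction.
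\end{proof}

\begin{lemma}\label{l:nil}
For generic $\nu$ we have $\nil_\nu=H^1(U)\cdot A_\nu$. The associated graded space of $R_\nu$ has the $t_I^\nu$ as a basis.
\end{lemma}
\begin{proof}
By Proposition \ref{p:degen}, each $t_I^\nu$ lifts to an even class $x_I\in A_\nu$. The ring $H^*(S_I)$ is generated by the image of $H^1(U)$. By induction on $w$, the space $F_wA_\nu$ is therefore spanned by $H^1(U)\cdot F_wA_\nu$ and the $x_I$ of level at most $w$. The elements of $H^1(U)\cdot A_\nu$ are nilpotent. A nonzero combination of the $x_I$ is not, since every power of its leading term is nonzero in $E_\infty$.
\end{proof}

Thus a nonzero $a\in R$ of generic weight $\nu$ has a leading term $\lead(a)$, which is a combination of monomials $t_I^\nu$ of a single level. The filtration is multiplicative. So if the weights of $a$, $b$ and $ab$ are all generic, then
\begin{equation}\label{e:lt}
\lead(a)\lead(b)\ne0\quad\Longrightarrow\quad ab\neq0\ \text{ and }\ \lead(ab)=\lead(a)\lead(b).
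\end{equation}

\subsection{Separating the sheets}
Products between different sheets vanish in $E_1$, but lifts to $R$ may have nonzero products of lower level. We correct for this. In this subsection we fix a generic $\nu$ with $m\ge1$ sheets through it, and assume that $\nu\in L_I$ for each of them.

\begin{lemma}\label{l:idem}
$R_\nu$ has a basis $\{y_I\}$, indexed by the sheets through $\nu$, such that $\lead(y_I)=t_I^\nu$ and $y_Iy_J=0$ for $I\ne J$.
\end{lemma}
\begin{proof}
The ring $C=\bigoplus_{j\ge0}R_{j\nu}$ is reduced. It has $C_0=\C$ by \eqref{e:wt0}, and $\dim C_j=m$ for $j\ge1$. Let $\q$ be a minimal prime of $C$. Binary forms factor over $\C$, so two linearly independent elements of the same degree in $C/\q$ would be algebraically independent. This is impossible because the dimensions are bounded. Hence $\dim(C/\q)_j\le1$.

Let $\q_1,\dots,\q_r$ be distinct minimal primes. Choose homogeneous elements $b_i$ of positive degree, with $b_i\notin\q_i$ and $b_i\in\q_l$ for $l\ne i$. Suitable powers of the $b_i$ have a common degree and are linearly independent. So $r\le m$, and we may take the $\q_i$ to be all the minimal primes. The injection $C_1\to\prod_i(C/\q_i)_1$ must then be an isomorphism, with $r=m$. This gives a basis $y_1,\dots,y_m$ of $C_1$ with $y_iy_l=0$ for $i\ne l$.

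By \eqref{e:lt}, no sheet occurs in the leading terms of two different $y_i$. There are $m$ sheets, so each leading term involves exactly one. Relabel and rescale.
\end{proof}

\begin{proposition}\label{p:local}
$R[y_I^{-1}]\cong\C[L_I]$ as a graded ring.
\end{proposition}
\begin{proof}
Fix $\mu\in M_U$. The weight $\mu$ part of $R[y_I^{-1}]$ is the direct limit, under multiplication by $y_I$, of the spaces
\[ P_j=y_I\,R_{(j-1)\nu+\mu}\subset R_{j\nu+\mu}. \]
Take $j$ large. Then $j\nu+\mu$ is generic, and every sheet through it passes through $\nu$. A nonzero $z\in P_j$ is killed by all $y_J$ with $J\neq I$. By \eqref{e:lt}, its leading term is a multiple of $t_I^{j\nu+\mu}$. It follows that $\dim P_j\le1$, and that $P_j=0$ unless $\mu\in L_I$.

Now let $\mu\in L_I$. Then $(j-1)\nu+\mu\in\sigma_I\cap L_I$, so this weight has an element with leading term on the sheet $I$. By \eqref{e:lt}, the space $P_j$ is nonzero and $y_I:P_j\to P_{j+1}$ is an isomorphism. Again by \eqref{e:lt}, a product of two nonzero homogeneous elements of $R[y_I^{-1}]$ is nonzero. Since $L_I$ is free abelian, the proposition follows.
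\end{proof}

\subsection{Proof of Theorem \ref{components}}
With $\nu$ as above, let $\p_I$ be the kernel of $R\to R[y_I^{-1}]$. It is prime by Proposition \ref{p:local}. It lies in every prime that does not contain $y_I$, so it is minimal. We have $\nu\in S_{\p_I}$ and $L_{\p_I}=L_I$, and $R/\p_I$ is the subring $\C[S_{\p_I}]$ of $\C[L_I]$. The $\p_I$ are distinct, because $y_J\in\p_I$ for $J\ne I$. They do not change when $\nu$ is replaced by $j\nu$ and $y_I$ by $y_I^j$.

Conversely, let $\p$ be a minimal prime such that $S_\p$ contains a generic vector $\nu$. After passing to a multiple, Lemma \ref{l:idem} applies to $\nu$. Some $y_I$ is not in $\p$, so $\p\supset\p_I$, and hence $\p=\p_I$. A monoid of rank at least $d$ is not contained in finitely many subspaces of dimension less than $d$. So every toric component contains a generic weight and is one of the $\p_I$. This proves (1) and (2).

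A symplectomorphism of Liouville manifolds of finite type is isotopic to an exact one \cite[Lemma 11.2]{CE}. An exact one induces an isomorphism on $SH^*$ built from Viterbo restriction maps \cite{Se}; see also \cite[Section 3]{HS}. These maps preserve products and homology classes of orbits. Now (3) follows from (2) and \eqref{e:mult}. \qed

\section{Vector Fields: Proof of Theorems \ref{reconstruct} and \ref{unique}}\label{s:vect}
A derivation $\delta$ of a commutative $\Q$-algebra preserves each minimal prime $\p$. Indeed, the set of $a$ with $\delta^ja\in\p$ for all $j\ge0$ is a prime ideal contained in $\p$. We apply this to the even part of $A$. For every odd $\eta$, the derivation $\delta_\eta$ then descends to $R$ and to each $R/\p$.

For even $a,b$ and odd $\eta$, the following hold in $R$:
\begin{equation}\label{e:div}
\Delta(a\eta)=a\,\Delta\eta+\delta_\eta(a),\qquad \delta_{a\eta}(b)=a\,\delta_\eta(b).
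\end{equation}
The first identity is \eqref{e:delta} modulo nilpotents. The second follows from the first and the Leibniz rule for $\delta_\eta(ab)$.

\subsection{Divergence}
Let $\p$ be a toric component. Write $x^s$ for the monomials of $R/\p=\C[S_\p]\subset\C[L_\p]$. A nonzero derivation of weight $\mu$ of this ring extends to $\C[L_\p]$. So $\mu\in L_\p$, and the derivation has the form
\begin{equation}\label{e:rho}
x^s\mapsto\rho(s)\,x^{s+\mu}
\end{equation}
for a nonzero homomorphism $\rho:L_\p\to\C$.

\begin{proposition}\label{p:div}
Let $\eta\in A_\mu$ be odd, and suppose $\delta_\eta$ acts on $R/\p$ by \eqref{e:rho}. Then $\Delta\eta=\rho(\mu)\,x^\mu$ in $R/\p$. In particular, if $\rho(\mu)\ne0$, then $\mu\in S_\p$.
\end{proposition}
\begin{proof}
Choose a generic $\nu\in S_\p$, and an even $y\in A_\nu$ that maps to $x^\nu$. Take $j$ so large that $\lambda=j\nu+\mu$ is generic. The class $y^j\eta$ is odd, hence nilpotent. By Lemma \ref{l:nil},
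\[ y^j\eta=\sum_l b_l\,\xi_l,\qquad \xi_l\in H^1(U),\quad b_l\in A_\lambda\text{ even}. \]
Let $b_l$ map to $c_l\,x^\lambda$, with $c_l\in\C$. Compare the derivations defined by the two sides. By \eqref{e:div} and Lemma \ref{l:euler}, we get $\rho=\sum c_l\,\xi_l$ on $L_\p$.

Now apply $\Delta$ to both sides. Since $\Delta\xi_l=0$, the same identities give
\[ x^{j\nu}\Delta\eta+\rho(j\nu)\,x^\lambda=\sum_lc_l\la\xi_l,\lambda\ra\,x^\lambda=\rho(\lambda)\,x^\lambda. \]
Divide by $x^{j\nu}$.
\end{proof}

\subsection{Locally finite vector fields}
From now on $c_1=0$, and we fix a $\Z$-grading on $A$. By \eqref{e:wt0}, the weight zero component of an odd class $\eta$ can be written uniquely as
\[ \eta_0=\eta^\flat+h,\qquad \eta^\flat\in H^1(U),\quad h\in H^3(U)\oplus H^5(U)\oplus\cdots. \]

\begin{lemma}\label{l:high}
Let $\p$ be any minimal prime and let $h$ be as above. If $\delta_h$ is diagonalizable on $R/\p$, then it vanishes there.
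\end{lemma}
\begin{proof}
The ring $R/\p$ inherits the $\Z$-grading, and $\delta_h$ is a sum of operators of positive degree. The lowest degree component of an eigenvector shows that its eigenvalue is zero.
\end{proof}

An operator is {\em locally finite} if every vector lies in a finite-dimensional invariant subspace.

\begin{proposition}\label{p:lf}
Let $\p$ be a toric component and let $\eta\in A$ be odd. If $\delta_\eta$ is locally finite on $R/\p$, then $\delta_\eta=\delta_{\eta^\flat}$ on $R/\p$.
\end{proposition}
\begin{proof}
Decompose $\eta=\sum\eta_\mu$ by weight. Let $\Gamma$ be the finite set of $\mu$ for which $\delta_{\eta_\mu}\neq0$ on $R/\p$. Suppose $\Gamma\not\subset\{0\}$. Choose a linear function $l$ whose maximum on $\Gamma\cup\{0\}$ is attained only at one point $\mu\ne0$. Write $\delta=\delta_{\eta_\mu}$ in the form \eqref{e:rho}.

There is $s\in S_\p$ such that $\delta^jx^s\ne0$ for all $j$. If $\rho(\mu)=0$, take any $s$ with $\rho(s)\ne0$; then $\delta^jx^s=\rho(s)^jx^{s+j\mu}$. If $\rho(\mu)\ne0$, Proposition \ref{p:div} allows us to take $s=\mu$; then $\delta^jx^\mu=j!\,\rho(\mu)^jx^{(j+1)\mu}$.

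By the choice of $l$, the component of $\delta_\eta^jx^s$ in weight $s+j\mu$ is $\delta^jx^s$. So the iterates $\delta_\eta^jx^s$ involve infinitely many weights, which contradicts local finiteness. Therefore $\delta_\eta=\delta_{\eta^\flat}+\delta_h$ on $R/\p$. The operator $\delta_h$ preserves the one-dimensional weight spaces, so it vanishes by Lemma \ref{l:high}.
\end{proof}

\subsection{Proof of Theorem \ref{reconstruct}}
Take $\phi$ and $\epsilon$ from Proposition \ref{p:morita}. Define linear maps
\[ g:M_U\otimes\C\to M_{U'}\otimes\C,\qquad g':M_{U'}\otimes\C\to M_U\otimes\C \]
by requiring, for all $\xi\in H^1(U)$ and $\xi'\in H^1(U')$,
\[ \la\xi',gs\ra=\la(\epsilon\,\phi^{-1}\xi')^\flat,s\ra,\qquad \la\xi,g's'\ra=\la(\epsilon\,\phi\,\xi)^\flat,s'\ra. \]
We may assume $d\ge d'=\dim U'$. Let $\p$ be a toric component of $R$; one exists by Theorem \ref{components}. Then $\p'=\phi(\p)$ is a minimal prime of $R'$, though we do not yet know that it is toric. The elements $\phi(x^s)$, $s\in S_\p$, form a basis of $R'/\p'$.

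First let $\xi'\in H^1(U')$. By Lemma \ref{l:euler}, the operator $\delta_{\xi'}$ is diagonalizable on $R'/\p'$. So the derivation of $R/\p$ defined by $\epsilon\,\phi^{-1}\xi'$ is locally finite. Proposition \ref{p:lf} gives
\[ \delta_{\xi'}\,\phi(x^s)=\la\xi',gs\ra\,\phi(x^s). \]
This holds for every $\xi'$. Hence $\phi(x^s)$ is homogeneous of weight $gs$, and $S_{\p'}=g(S_\p)$.

Next let $\xi\in H^1(U)$, and put $\eta=\epsilon\,\phi\,\xi$. On $R'/\p'$, the operator $\delta_\eta$ multiplies $\phi(x^s)$ by $\la\xi,s\ra$. It thus preserves the weights of $U'$, so
\[ \delta_\eta=\delta_{\eta_0}=\delta_{\eta^\flat}+\delta_h\quad\text{on }R'/\p'. \]
Both $\delta_\eta$ and $\delta_{\eta^\flat}$ are diagonal in the basis $\phi(x^s)$. Therefore $\delta_h$ is diagonal too, and it vanishes by Lemma \ref{l:high}. We obtain $\la\xi,s\ra=\la\eta^\flat,gs\ra$ for every $\xi$. This says that $g'gs=s$ for $s\in S_\p$.

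In particular $g$ is injective on $L_\p$, so $L_{\p'}$ has rank $d\ge d'$. Thus $\p'$ is a toric component, and $d=d'$ by Theorem \ref{components}(1). The argument now applies with $U$ and $U'$ exchanged, so $\phi$ is a bijection on toric components. By Theorem \ref{components}, the lattice $M_U^0$ is the sum of the $L_\p$. Hence $g$ and $g'$ restrict to inverse isomorphisms between $M_U^0$ and $M_{U'}^0$.

Suppose $k=\Z$. By Proposition \ref{p:morita}(2) and \eqref{e:wt0}, the map $\xi'\mapsto(\epsilon\,\phi^{-1}\xi')^\flat$ takes $H^1(U';\Z)$ into $H^1(U;\Z)$. Thus $g(M_U)\subset M_{U'}$, and likewise $g'(M_{U'})\subset M_U$. So $g$ identifies the saturations of $M_U^0$ and $M_{U'}^0$. It then preserves the indices in \eqref{e:mult}, and Theorem \ref{components}(2) finishes the proof. \qed

\subsection{Proof of Theorem \ref{unique}}
By Theorem \ref{reconstruct} and Proposition \ref{p:morita}(3), the varieties $U$ and $U'$ have the same dimension and the same Betti numbers. Put $n=b_1(U)$. Since $M_U^{\rm sat}=M_U$, the lattice $M_{U'}^{\rm sat}$ has rank $n=b_1(U')$. So the meridians span $H_1(U';\Q)$, and $q(U')=0$. Hence $U'$ is closed in its intrinsic torus. After identifying that torus with $M_U\otimes\C^*\cong(\C^*)^n$ by $g$, the two varieties have the same tropicalization.

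(1) The tropicalization with its multiplicities determines the degree of the closure in $\mathbb P^n$ \cite[Section 3.6]{MS}. So the varieties $U'$ all occur in a single family, over a constructible subset of a Chow variety. Apply resolution of singularities at the generic points of the base, and use noetherian induction. This divides the base into finitely many connected pieces, over each of which the family has a compactification as in the definition of deformation equivalence.

(2) Here $U'$ is a hypersurface in $(\C^*)^n$. Its reduced equation $f'$ has Newton polytope a translate of $Q$, and $|\chi(U')|=\Vol(Q)$. For a Laurent polynomial with polytope $Q$, the zero set has $|\chi|=\Vol(Q)$ if and only if the principal $A$-determinant does not vanish \cite[Theorem 13]{ABB}, \cite{Es}. This is equivalent to nondegeneracy \cite[Chapter 10]{GKZ}. \qed

\subsection{Proof of the Main Theorem}
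Proposition \ref{p:hyp}(3) gives (4) $\Rightarrow$ (3). Deformation equivalent varieties have homotopic Liouville structures \cite{Se}, and hence isomorphic completions \cite[Proposition 11.8]{CE}. So (3) implies (1) and (2). By Proposition \ref{p:hyp}(1), we have $M_\hcal^{\rm sat}=M$, and $\Trop(\hcal)$ is the tropical hypersurface of $Q$. Thus (2) $\Rightarrow$ (4) by Theorem \ref{components}(3), and (1) $\Rightarrow$ (4) by Theorem \ref{reconstruct}.

It remains to treat an equivalence over $\C$. By Proposition \ref{p:hyp}(2), the lattice $M_\hcal^0$ is the sum of the $M\cap e^\perp$, over the primitive edge vectors $e$ of $Q$. The condition on edges says that this sum surjects onto $M/pM$ for every prime $p$. So $M_\hcal^0=M$. Theorem \ref{reconstruct} then gives an embedding $g:M\to M'$ with image $M^0_{\hcal'}$, of some finite index $j$.

Let $e'$ be a primitive edge vector of $Q'$. The image of $g$ contains $M'\cap e'^\perp$, so $g^*e'$ is $j$ times a primitive vector of $N$. By Theorems \ref{components} and \ref{reconstruct}, the map $g$ preserves the number of sheets through a generic point. These numbers are the edge lengths, by Proposition \ref{p:hyp}(2). Hence $g^*Q'$ and $jQ$ have the same tropical hypersurface with multiplicities, so they are translates. Taking volumes gives $j\Vol(Q')=j^n\Vol(Q)$. But $\Vol(Q')=\Vol(Q)$ by Propositions \ref{p:morita}(3) and \ref{p:hyp}(1). So $j=1$, and (4) holds. \qed

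\end{document}
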